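# Folkman numbers are exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a $K_{k+1}$-free graph on $2^{O(k)}$ vertices in which every red/blue edge-colouring contains a monochromatic $K_k$. This proves a conjecture of Conlon, Fox and Sudakov, and is optimal up to the constant in the exponent. The best previous bound was $2^{O(k^3)}$.

## 1. Introduction

The *Folkman number* $f(k)$ is the least order of a $K_{k+1}$-free graph in which every red/blue edge-colouring contains a monochromatic $K_k$. Answering a question of Erdős and Hajnal, Folkman [8] proved that $f(k)$ is finite. His proof and that of Nešetřil and Rödl [13] give enormous bounds.

Using hypergraph containers, Rödl, Ruciński and Schacht [14] proved $f(k)\le 2^{O(k^4\log k)}$. Balogh and Samotij [4] improved this to $2^{O(k^3)}$, which to our knowledge is the best bound to date. From below, $f(k)\ge R(k)\ge 2^{k/2}$, where $R(k)$ is the Ramsey number. Conlon, Fox and Sudakov [6, §3.2] conjectured that $f(k)$ is at most exponential in $k$. We prove this.

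**Theorem.** *There is an absolute constant $A$ such that $f(k)\le e^{Ak}$ for all $k\ge2$. Hence $f(k)=2^{\Theta(k)}$.*

The proof is specific to two colours, and we do not optimise $A$.

**Method.** We start from the idea used by Hàn, Retter, Rödl and Schacht [11] for Ramsey graphs of large girth. Random sparsification destroys forbidden configurations, while a robust Ramsey property survives at an explicit polynomial cost, because its possible failures can be counted efficiently. We sparsify vertices instead of edges, keeping one random slice of each fibre of a product. Lemmas 3 and 4 take the place of the container theorem. The exponents in these lemmas do not depend on $k$.

Suppose a colouring has no monochromatic $K_k$. We force it to contain $K_{s+1}$-free sets that are rich in blue copies of $K_s$. By symmetry the same can be done in red. Joining such sets takes us from clique size about $z^2k$ to clique size $zk$. This multiplies the logarithm of the order by $O(z^{-0.02})$ and adds $O(z^{0.48}k)$, so the total is $O(k)$.

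Cartesian products of Ramsey graphs already appear in Folkman's proof. For induced Ramsey numbers, where the exponential bound is due to Aragão, Campos, Dahia, Filipe and Marciano [3], Nenadov [12] also alternates amplification with joins obtained by dependent random choice, and uses a shattering argument. Our additional difficulty is to control the clique number exactly.

**Conventions.** Logarithms are natural, and the *density* of a subset is its relative size. Let $h\ge3$ be a constant, chosen in Section 6, and put $C=2^h$. By Folkman's theorem, fix a $K_{C+1}$-free graph $F$ in which every colouring has a monochromatic $K_C$. Put $D=2^{|F|+1}+2$.

The constants $M_1,M_2,M_3\ge1$ and those in $O(\cdot)$ do not depend on $h$. Since $f(k)$ is finite, we may assume that $k$ is large in terms of $h$. Put
$$\theta=e^{-\sqrt k}.$$
A *colouring* is an edge-colouring with colours $\mathrm R$ (red) and $\mathrm B$ (blue). It is *admissible* if it has no monochromatic $K_k$.

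## 2. Four lemmas

For $p$ a power of two, a *line* is an affine line in $\mathbb F_p^3$ with direction $(1,z,z^2)$ for some $z\in\mathbb F_p$. There are $p^3$ lines. Any three distinct directions are linearly independent, so:

**(L)** A set of at least two pairwise collinear points lies on exactly one line.

The first lemma is a variant of constructions of Brown and Rödl [5] and Dudek and Rödl [7].

**Lemma 1.** *Let $\Omega$ be a finite set of "roles", let $0<\mu\le1$, and let $p\ge100|\Omega|^2/\mu^2$. There are maps $r_\ell:\ell\to\Omega$, one for each line, with the following property. Given at most $|\Omega|$ sets $U_i\subseteq\mathbb F_p^3\times\Omega$ of density at least $\mu$, some line $\ell$ contains, for every $i$, a point $u_i$ with $(u_i,r_\ell(u_i))\in U_i$.*

*Proof.* Put $w=|\Omega|$ and choose all roles independently and uniformly. Fix $U_1,\dots,U_w$, and let $\phi_i(u)$ be the density of $U_i$ in $\{u\}\times\Omega$.

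A nonzero vector is orthogonal to at most two of the $p$ directions. By Parseval's identity, the average of $\phi_i$ on a random line therefore has variance at most $2/p$. By Chebyshev's inequality, on at least half the lines all $w$ averages are at least $\mu/2$. These lines fail independently, each with probability at most $we^{-\mu p/2}\le e^{-49w^2}$. Take a union bound over the at most $2^{w^2p^3}$ choices of the sets. ∎

The second lemma is dependent random choice (see [9]).

**Lemma 2.** *Let $\tau\ge1$ and $\gamma=\exp(-2\tau-\sqrt{\tau\log 2n})$. Suppose a bipartite graph between $S$ and $T$ has density at least $\rho$, where $|S|\le n$. Let $t\ge1$ satisfy $\rho^t\ge e^{-\tau}$. Then $S$ has a subset of density at least $\gamma$ in which every $t$ vertices have at least $\gamma|T|$ common neighbours.*

*Proof.* Put $g=\lceil\sqrt{\log(2n)/\tau}\rceil$. The common neighbourhood of $gt$ independent random vertices of $T$ has expected size at least $\rho^{gt}|S|$. The expected number of its $t$-subsets with fewer than $\rho(2n)^{-1/g}|T|$ common neighbours is at most $n^t\rho^{gt}(2n)^{-t}\le\rho^{gt}/2$. Delete a vertex from each such subset. Both $\rho^{gt}/2$ and $\rho(2n)^{-1/g}$ are at least $\gamma$. ∎

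The *fibres* of a product $J\times X\times Y$ are the sets $\{u\}\times X\times Y$. A *section* (fixing $Y$) is a set
$$V_\sigma=\{(u,x,\sigma(u)):u\in J,\ x\in X\},\qquad \sigma\in Y^J.$$
A random section has $\sigma$ uniform. The next proof adapts a counting argument of Alon, Ben-David, Cesa-Bianchi and Haussler [1].

**Lemma 3.** *Let $0<\mu\le1$, $n=|X||Y|$ and $|J|\ge(2n/\mu)^{M_1}$. Let $\mathcal F$ be a family of subsets of $J\times X\times Y$ that is closed under taking subsets. Suppose that the largest member of $\mathcal F$ inside a random section has expected density at least $\mu$ in that section.*

*Then there are $J'\subseteq J$ with $|J'|\ge|J|^{0.99}$ and $W\subseteq J'\times X\times Y$, of density at least $\mu^2/96$ in each fibre over $J'$, such that $W\cap V_\sigma\in\mathcal F$ for every $\sigma$.*

*Proof.* Put $q=|Y|$ and $r=\lceil\mu|J|/4\rceil$. A *letter* is a pair $(S,y)$ with $S\subseteq X$ of density at least $\mu/4$ and with *value* $y\in Y$. A word $(S_u,y_u)_{u\in I}$ describes the set $\bigcup_{u\in I}\{u\}\times S_u\times\{y_u\}$.

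With probability at least $\mu/2$, a random section contains a member of $\mathcal F$ of density at least $\mu/2$. It then contains a member described by a word on $r$ coordinates. There are at most $(4e/\mu)^r$ choices for these coordinates. Hence, for some $r$-set $I$, there is a set $\Sigma$ of words on $I$ that describe members of $\mathcal F$, have distinct sequences of values, and satisfy
$$|\Sigma|\ge\frac\mu2\Big(\frac{\mu q}{4e}\Big)^r\ge\Big(\frac{\mu q}{12}\Big)^r.$$

Put $g=\lceil\mu q/24\rceil$. A *box* consists of a set $J'\subseteq I$, possibly empty, and for each $u\in J'$ a set of $g$ letters with distinct values. A set of words *shatters* the box if every choice of one of these letters at each $u\in J'$ extends to one of the words. It suffices to find a box shattered by $\Sigma$ with $|J'|\ge|J|^{0.99}$: the union of the sets described by its letters is the required $W$.

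If $g=1$, any word gives such a box. So assume $g\ge2$, and note that $|\Sigma|\ge2^r(g-1)^r$. Put $b=2rq2^n$, and let $\mathrm{sh}(\Sigma')$ count the boxes shattered by $\Sigma'$.

*Claim. If $\Sigma'\subseteq\Sigma$ and $|\Sigma'|>2(g-1)^r$, then some $\Sigma''\subseteq\Sigma'$ has $|\Sigma''|\ge|\Sigma'|/b$ and $\mathrm{sh}(\Sigma')\ge\frac g{g-1}\mathrm{sh}(\Sigma'')$.*

Call a value *rare at $u$* if fewer than $|\Sigma'|/(2rq)$ words of $\Sigma'$ have it at $u$. At least half the words use no rare value, so some coordinate $u$ has $g$ values that are not rare. For each of them take its most frequent letter at $u$. The words with these letters form sets $\Sigma_1,\dots,\Sigma_g$, each of size at least $|\Sigma'|/b$.

A box shattered by some $\Sigma_i$ does not use $u$ and is shattered by $\Sigma'$. A box shattered by all the $\Sigma_i$ yields a second box shattered by $\Sigma'$, obtained by adding our $g$ letters at $u$. Thus $\mathrm{sh}(\Sigma')\ge\frac1{g-1}\sum_i\mathrm{sh}(\Sigma_i)$, which proves the claim.

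The claim can be applied at least $(r-1)/\log_2b$ times in succession. Hence $\log\mathrm{sh}(\Sigma)\ge(r-1)/(g\log_2b)$. There are at most $(1+r2^n)^d\le b^d$ boxes on at most $d$ coordinates. So some shattered box has at least $(r-1)/(n\log_2^2b)$ coordinates. This is at least $|J|^{0.99}$ when $M_1$ is large. ∎

The last lemma is a form of cut-norm sampling (compare [2, 10]). Let $V_1,V_2$ be copies of $[L]\times X$, let $\phi:V_1\times V_2\to[-1,1]$, and let $\alpha_1,\alpha_2\ge0$. For nonempty $T_a\subseteq V_a$ put
$$\Delta(T_1,T_2)=\max_{S_1\subseteq T_1,\,S_2\subseteq T_2}\left(\frac{\sum_{S_1\times S_2}\phi}{|T_1||T_2|}-\alpha_2\frac{|S_1|}{|T_1|}-\alpha_1\frac{|S_2|}{|T_2|}\right).$$

**Lemma 4.** *Let $L$ be large and $\log|X|\le L^{1/4}$. Form $T_a\subseteq V_a$ by choosing one point from each set $\{j\}\times X$, all choices being uniform and independent. With probability at least $1-e^{-\sqrt L}$,*
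$$\Delta(T_1,T_2)\le\Delta(V_1,V_2)+6L^{-1/8}.$$

*Proof.* Put $\varepsilon=L^{-1/8}$ and fix a nonempty $T\subseteq V_2$. We show that $\Delta(T_1,T)\le\Delta(V_1,T)+3\varepsilon$ with failure probability at most $e^{-\sqrt L}/2$. Applying this once on each side proves the lemma.

For $S\subseteq T$ put $\xi_S(v)=\big(\frac1{|T|}\sum_{b\in S}\phi(v,b)-\alpha_2\big)_+$. Then
$$\Delta(T_1,T)=\max_S\big(\mathbb E_{v\in T_1}\xi_S(v)-\alpha_1|S|/|T|\big),$$
and likewise with $V_1$ in place of $T_1$.

Let $g=\lceil L^{1/4}\rceil$ and set $\phi(v,*)=0$. For each *fingerprint* $\mathbf b\in(T\cup\{*\})^g$ put $\xi_{\mathbf b}(v)=\big(\frac1g\sum_j\phi(v,b_j)-\alpha_2\big)_+$. There are $e^{O(\sqrt L)}$ fingerprints. By Hoeffding's inequality, each violates
$$\mathbb E_{T_1}\xi_{\mathbf b}\le\mathbb E_{V_1}\xi_{\mathbf b}+\varepsilon$$
with probability at most $e^{-2L^{3/4}}$. So we may assume that none does.

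Given $S$, sample the $b_j$ independently from $T$ and replace those outside $S$ by $*$. For every $v$ we have $\mathbb E_{\mathbf b}|\xi_{\mathbf b}(v)-\xi_S(v)|\le g^{-1/2}\le\varepsilon$. Averaging over $\mathbf b$ gives $\mathbb E_{T_1}\xi_S\le\mathbb E_{V_1}\xi_S+3\varepsilon$. ∎

## 3. Seeds and gadgets

Suppose the vertices of a graph are partitioned into *cells*. The *span* of a set is the number of cells it meets. A set is *transversal* if it meets each cell at most once.

**Definition.** An *$s$-seed* is a $K_{k+1}$-free graph, partitioned into cells, in which every clique has span at most $s$ and every admissible colouring has a transversal blue $K_s$.

A $k$-seed has no admissible colouring. Our goal is therefore a $k$-seed of exponential order.

A *type* is a pair $(c,x)$ consisting of a colour and a positive integer. In a coloured graph, a set is *free* for this type if it contains no $K_x$ of colour $c$. (For $x=1$, only the empty set is free.)

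A *core* of a set $X$, with *accuracy* $\delta$, is a subset of $X$ containing no free set of size at least $\delta|X|$. Subsets of cores are cores, and a core remains a core when $\delta$ is increased. All accuracies will be at most $\theta$.

A *marking* of type $(c,x)$ is a finite list of partitions of the vertex set into $K_{x+1}$-free *blocks*, together with a probability distribution on the list.

**Definition.** A *gadget* is a $K_{k+1}$-free graph with markings of distinct types, an accuracy for each marking, and a *weight* $0<\eta\le1/4$, such that the following holds. For every admissible colouring, one can choose a core in each block of each listed partition so that all but at most a $\theta/\eta$ fraction of the vertices are rich in some marking. Here a vertex is *rich* in a marking if it lies in the core of its block with probability at least $\eta$.

Write $n(G)$ for the largest block size and $m(G)$ for the greatest list length. The *cost* of $G$ is $\log\max(|G|,m(G))$. We use three simple facts.

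- Exchanging the colours in all types gives another gadget.
- We may add a marking of any new type, consisting of the partition into singletons.
- A single vertex is a gadget of type $(c,1)$, with any accuracy and weight $1/4$.

Our markings will consist of sections. Consider a coloured graph on $J\times X\times Y$, and fix a type and an accuracy $\delta$. From each section $V_\sigma$, repeatedly remove free sets of size at least $\delta|V_\sigma|$, by some fixed rule, for as long as possible. The removed sets are the *pieces* of the section, and there are at most $1/\delta$ of them. What remains is its *standard core*. A vertex is *covered* if it lies in the standard core of at least half the sections containing it.

An uncovered vertex lies in a piece of a random section with probability at least $1/(2|Y|)$. This gives:

**(U)** If a set $W$ of uncovered vertices has density $\beta$ in $J'\times X\times Y$, where $J'\subseteq J$, then the largest free subset of $W$ in a random section of $J'\times X\times Y$ has expected density at least $\beta\delta/2$.

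**Lemma 5.** *Let $\Gamma$ be a graph on $J\times X\times Y$, fix a type and an accuracy, and let $m\ge8|\Gamma|^2$. There is a list of $m$ partitions of $\Gamma$ into sections such that, in every colouring, each covered vertex lies in the standard core of its block for at least $m/4$ of the partitions.*

*Proof.* Identify $Y$ with a cyclic group. A random $\sigma$ gives the partition $\{V_{\sigma+y}:y\in Y\}$, in which the block of a given vertex is a uniformly random section through it. Take $m$ such partitions independently. A given colouring and covered vertex fail with probability at most $e^{-m/8}$, and there are fewer than $e^{|\Gamma|^2}$ such pairs. ∎

**Lemma 6.** *If $G$ is an $x$-seed and $\delta\le\theta$, there is a gadget with the single type $(\mathrm B,x)$, accuracy $\delta$, weight $1/4$ and cost at most $M_2\log(|G|/\delta)$. It has a partition into cells for which every clique has span at most $x$ and every block is transversal.*

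*Proof.* Put $\beta=(\theta\delta/2)^2/96$. Apply Lemma 1 to $Y=\mathbb F_p^3$ with role set $V(G)$ and $\mu=\beta/|G|$. Join two points of a line when their roles on it are adjacent in $G$.

Let $\Omega$ be the set of pairs $(P,\ell)$, where $P$ is a cell of $G$ and $\ell$ is a line of $Y$. Apply Lemma 1 to $J=\mathbb F_{p'}^3$ with role set $\Omega$ and $\mu=|J|^{-0.01}/|\Omega|$. We can take $p,p'\le(|G|/\delta)^{O(1)}$, with $J$ large enough for the use of Lemma 3 below.

On $J\times Y$, put a copy of the graph $Y$ in each fibre. The fibres are the new cells. For a line $\ell'$ of $J$, give $(u,y)$ the *$\ell'$-label* $r_\ell(y)$ if $u\in\ell'$ has role $(P,\ell)$, $y\in\ell$ and $r_\ell(y)\in P$. Join two vertices if their $\ell'$-labels are adjacent and lie in different cells of $G$.

By (L), a clique within a fibre maps injectively to a clique of $G$. Any other clique lies over a single line $\ell'$. Its labels map it injectively to a clique of $G$, and different fibres map to different cells. So cliques have size at most $k$ and span at most $x$. In particular, sections (with $X$ a single point) are $K_{x+1}$-free.

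Take an admissible colouring, and suppose that more than a $\theta$ fraction of the vertices are uncovered. By (U) and Lemma 3, there is a set $W$ that meets every section in a free set and has density at least $\beta$ in each fibre over some $J'$ with $|J'|\ge|J|^{0.99}$.

For each $u\in J'$, Lemma 1 gives a line $\ell_u$ of $Y$ on which the points of $W$ over $u$ take all roles. Now apply Lemma 1 in $J$ to the sets $\{(u,(P,\ell_u)):u\in J'\}$, one for each cell $P$. This gives a copy of $G$ in $W$ whose cells lie in distinct fibres. Its transversal blue $K_x$ lies in a section, a contradiction.

Lemma 5 now supplies the marking. ∎

## 4. Joining gadgets

Fix $s\le k$ and a number $n_*$. In this section red types have size at most $k$, and blue types have size at most $s$. We assume that all graphs constructed have at most $n_*$ vertices; this is checked in Section 5. Put
$$\tau=2\sqrt{ks},\qquad \gamma=e^{-2\tau-\sqrt{\tau\log2n_*}},\qquad \rho_{\mathrm R}=1-\frac s{2k},\qquad \rho_{\mathrm B}=\frac s{4k}.$$
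Then $\gamma\le\theta$, and
$$\rho_{\mathrm R}^{\,k}\ge e^{-\tau},\qquad \rho_{\mathrm B}^{\,s}\ge e^{-\tau},\qquad 1-\rho_{\mathrm R}-\rho_{\mathrm B}\ge\frac1{4k}.\tag{1}$$

### 4.1 The general construction

Take at most four gadgets $G_i$, the *inputs*, and declare one marking of each to be *active*. Call an input red or blue according to its active type. Let $H$ be the Cartesian product of the inputs. A *row* is obtained by fixing all coordinates but one. Every clique of $H$ lies in a row.

A choice of one active partition from each input gives a partition $\Pi$ of $H$ into blocks
$$\Phi=\prod_iX_i=X^{\mathrm R}\times X^{\mathrm B},$$
where $X^c$ is the product over the inputs of colour $c$. In $[N]\times\Phi$, *red sections* fix $X^{\mathrm B}$ and *blue sections* fix $X^{\mathrm R}$.

Let $\Gamma$ be a graph on $[N]\times\Phi$ that induces $H[\Phi]$ on each fibre. In a colouring of $\Gamma$, a set is *solid* if it meets each row of each fibre in a core of that row, for the active type and accuracy of the corresponding input.

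Fix *output* types $(\mathrm R,x)$ and $(\mathrm B,y)$, with accuracies $\delta_{\mathrm R}$ and $\delta_{\mathrm B}$. These define the standard cores of the red and blue sections respectively. We call $\Gamma$ a *connector* if:

- **(C1)** $\Gamma$ is $K_{k+1}$-free, its red sections are $K_{x+1}$-free, and its blue sections are $K_{y+1}$-free.
- **(C2)** In every colouring, each solid set has at most $\theta|\Gamma|$ vertices that are covered in neither colour.

**Lemma 7.** *Suppose $N$ is a power of two and every block $\Phi$ has a connector on $[N]\times\Phi$. Then there is a gadget $G$ whose types are the output types and the inactive types of the inputs. Each type has the largest of the accuracies with which it occurs among these. With $\eta_0=\prod\eta(G_i)$, $n_0=N\prod n(G_i)$ and $m_0=\prod m(G_i)$, we have*
$$\eta(G)=\frac{\eta_0}{80},\qquad n(G)\le n_0,\qquad m(G)\le12n_0^2m_0,\qquad |G|\le(2Nm_0)^3\prod|G_i|.\tag{2}$$

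*Proof.* Take a power of two $p\in[Nm_0,2Nm_0]$. Give each $\Pi$ its own direction in $\mathbb F_p^3$, and split the lines of that direction into *segments* of $N$ points. Place a copy of $H$ over each point. For each $\Pi$, each of its segments $I$ and each block $\Phi\in\Pi$, place a connector on $I\times\Phi$. By (L), every clique lies in a copy of $H$ or in one connector. So the resulting graph $G$ is $K_{k+1}$-free.

Each inactive marking of $G_i$ gives a marking of $G$, by using the same partition in all rows corresponding to $G_i$. We also define a marking of each output type. Apply Lemma 5 to every connector with $m=8n_0^2$. Choose $\Pi$ from the product distribution and $j\in[m]$ uniformly, and split each connector belonging to $\Pi$ by its $j$th partition. Finally, merge markings of the same type by taking their uniform mixture. At most five are merged at a time.

Given an admissible colouring, choose cores in every row of every copy of $H$, as in the definition of a gadget. All but a $4\theta/\eta_0$ fraction of the vertices are rich in each of their rows. Let $v$ be such a vertex. If $v$ is rich in an inactive marking, then it is rich in $G$.

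Otherwise, let $Z_\Pi$ be the set of vertices that lie, in each of their rows, in the active core determined by $\Pi$. By independence, $\Pr(v\in Z_\Pi)\ge\eta_0$. The set $Z_\Pi$ is solid in each connector belonging to $\Pi$. Call a vertex of $Z_\Pi$ *lost* if it is covered in neither colour there. By (C2) and Markov's inequality, at most a $2\theta/\eta_0$ fraction of all vertices are lost with probability at least $\eta_0/2$.

If $v$ is not among them, then for some colour it is covered with probability at least $\eta_0/4$. In the merged marking it then lies in a core with probability at least $\frac15\cdot\frac14\cdot\frac{\eta_0}4=\eta(G)$. The exceptional fraction is at most $6\theta/\eta_0\le\theta/\eta(G)$. ∎

### 4.2 Multiplying by $C$

**Lemma 8.** *Let $\delta\le\gamma^D$. Suppose there are two inputs, with active types $(\mathrm R,t_{\mathrm R})$ and $(\mathrm B,t_{\mathrm B})$ and accuracy $\delta^{12}$. For every power of two $p\ge(|\Phi|/\delta)^{M_3}$ there is a connector with $N=p^3$, output types $(c,Ct_c)$ and output accuracies $\delta$.*

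*Proof.* Apply Lemma 1 with role set $V(F)$ and $\mu=N^{-0.02}/|F|$. Join two fibres completely if their base points lie on a line and have adjacent roles on it. By (L), a clique meets at most $C$ fibres. Within each fibre it lies in a row, so (C1) holds.

Suppose (C2) fails for a solid set $Z$. The vertices of $Z$ covered in neither colour form a set $W$ of density greater than $\theta$. Apply (U) and Lemma 3 to the red sections and the red-free subsets of $W$. We obtain $W_1\subseteq W$, of density at least $\delta^4/384$ in each of at least $N^{0.99}$ fibres.

Over these fibres, apply (U) and Lemma 3 to the blue sections and the blue-free subsets of $W_1$. We obtain $W_2\subseteq W_1$, of density at least $\delta^{11}$ in each of at least $N^{0.98}$ fibres. For both colours $c$, the set $W_2$ meets every section of colour $c$ in a $(c,Ct_c)$-free set.

By Lemma 1, some of these fibres are joined according to a copy of $F$. Let $S_u$, for $u\in V(F)$, be their intersections with $W_2$.

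For a nonempty clique $P$ of $F$ and a colour $c$, call $(P,c)$ *live* if there is a clique of colour $c$ that consists, for each $u\in P$, of $t_c$ vertices of $S_u$ in one row of the input of colour $c$. Such a clique lies in a section of colour $c$. Hence no pair with $|P|=C$ is live.

As long as some live pair can be made non-live by replacing each $S_u$ with a subset of relative density at least $\gamma$, make such a replacement. This happens at most $2^{|F|+1}=D-2$ times. Afterwards:

- (i) Live pairs stay live on passing to subsets of relative density at least $\gamma$.
- (ii) Every subset of $S_u$ of relative density at least $\gamma^2$ contains, for each $c$, a $K_{t_c}$ of colour $c$ in a row of the input of colour $c$.

Property (ii) holds because such a subset is solid and has density at least $\delta^{11}\gamma^D\ge\delta^{12}$ in its fibre.

Order $V(F)$. For each edge $uv$ with $u<v$, every vertex of $S_u$ has density at least $\rho_c$ to $S_v$ in some colour $c$. Choose $S_u'\subseteq S_u$, of relative density at least $2^{-|F|}\ge\gamma$, on which these colours depend only on $v$. This colours the edges of $F$. Let $u_1<\dots<u_C$ form a monochromatic clique, of colour $c$.

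We show by downward induction on $i$ that $(\{u_i,\dots,u_C\},c)$ is live. For $i=C$, use (ii). For $i<C$, join a vertex of $S'_{u_i}$ to a tuple in $\prod_{j>i}S_{u_j}$ if all edges between them have colour $c$. This bipartite graph has density at least $\rho_c^C$.

By (1), Lemma 2 and (ii), the set $S'_{u_i}$ contains a $K_{t_c}$ as in (ii) whose common neighbourhood has density at least $\gamma$. This neighbourhood is a product of subsets of the $S_{u_j}$, each of relative density at least $\gamma$. Now (i) completes the induction. The case $i=1$ is a contradiction. ∎

### 4.3 Adding

Suppose each input is assigned to side 1, is assigned to side 2, or is *shared* by both sides. Suppose each side $a\in\{1,2\}$ has exactly one red and one blue input, with active types $(\mathrm R,x_a)$ and $(\mathrm B,y_a)$, where
$$x_2\le x_1\le\lceil k/2\rceil,\quad x_1+x_2\le k,\qquad y_2\le y_1\le\lceil s/2\rceil,\quad y_1+y_2\le s.\tag{3}$$
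Write $\Phi=X_0\times Y_1\times Y_2$, where $X_0$ comes from the shared inputs and $Y_a$ from the inputs assigned only to side $a$. Put $q=|Y_1||Y_2|$. It will be important that $N$ below does not depend on $|X_0|$.

**Lemma 9.** *Suppose all active accuracies are at most $\delta:=\gamma^3\delta_{\mathrm R}\delta_{\mathrm B}$. For every power of two $p\ge(q/\delta)^{M_3}$ there is a connector with $N=p^6$, output types $(\mathrm R,x_1+x_2)$ and $(\mathrm B,y_1+y_2)$, and output accuracies $\delta_{\mathrm R},\delta_{\mathrm B}$.*

*Proof.* Put $L=p^3$, $q_a=|Y_{3-a}|$ and $\mu=\theta\delta_{\mathrm R}\delta_{\mathrm B}/8\ge\delta$. Identify $[N]$ with $\mathbb F_p^3\times[L]$. The $L$ fibres over a point $u$ form a *group*. A *wing on side $a$* is the subset of a group obtained by fixing the $Y_{3-a}$-coordinate.

Apply Lemma 1 with role set $\{1,2\}\times Y_1\times Y_2$ and density $\mu/(4q)$. The role $(a,b_1,b_2)$ at $u$ designates the wing on side $a$ with fixed coordinate $b_{3-a}$. Whenever two points of a line designate wings on opposite sides, join these wings completely.

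By (L), a clique not contained in a fibre lies in two joined wings and meets one fibre in each. Its size is at most $\sum_a\max(x_a,y_a)$, which is at most $k$ by (3). In a red or blue section its size is at most $x_1+x_2$ or $y_1+y_2$ respectively. This proves (C1).

Suppose (C2) fails for a solid set $Z$. Take independent random red and blue sections $V^{\mathrm R}$ and $V^{\mathrm B}$. Their intersection $T$ has one point in each fibre. Conditional on $v\in T$, they are independent uniform sections through $v$. So the expected number of points of $T\cap Z$ outside both standard cores is at least $\theta N/4$. Consequently, with probability at least $\theta/8$:

- (a) There are pieces $S^{\mathrm R}$ of $V^{\mathrm R}$ and $S^{\mathrm B}$ of $V^{\mathrm B}$ such that $T'=T\cap Z\cap S^{\mathrm R}\cap S^{\mathrm B}$ has at least $\mu N$ points.

We also require two further events, for both colours $c$. Put $\alpha_a=2\delta/(\gamma q_a)$.

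- (b) Each wing on side $a$ contains at most $2L|X^c|/q_a$ vertices of $V^c$.
- (c) For each piece $S$ of $V^c$ and each joined pair of wings $\Lambda_1,\Lambda_2$, the conclusion of Lemma 4 holds for the following data. The sets $V_a$ and $T_a$ are the intersections of $V^c$ and $T$ with the group of $\Lambda_a$. The function $\phi(v,v')$ equals $\mathbf 1[vv'\text{ has colour }c]-\rho_c$ on $(S\cap Z\cap\Lambda_1)\times(S\cap Z\cap\Lambda_2)$, and is zero elsewhere.

The bound in (b) is twice the mean, so each instance fails with probability at most $e^{-2L/q^2}\le e^{-\sqrt L}$. For (c), condition on $V^c$. Then the $T_a$ are distributed as in Lemma 4, and $\log|X^c|\le\log n_*\le1/\gamma\le L^{1/4}$. The total failure probability is at most $(4Lq+2L^2/\delta)e^{-\sqrt L}<\theta/8$. Fix sections satisfying (a), (b) and (c).

We claim that $\Delta(V_1,V_2)\le0$ in (c). It suffices to consider sets $S_a\subseteq S\cap Z\cap\Lambda_a$. If some $S_a$ has density less than $\alpha_a$ in $V_a$, one of the subtracted terms in $\Delta$ dominates.

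Otherwise, by (b), each subset of $S_a$ of relative density at least $\gamma$ has density at least $\delta$ in $V^c\cap\Lambda_a$. This set is a union of rows of the input of colour $c$ on side $a$. As $Z$ is solid, the subset contains a clique of that input's active type. If colour $c$ had density at least $\rho_c$ between $S_1$ and $S_2$, Lemma 2 would give two such cliques completely joined in colour $c$. This is impossible because $S$ is free. So $\sum_{S_1\times S_2}\phi<0$, which proves the claim.

Call a wing on side $a$ *heavy* if it contains at least $\mu L/(2q_a)$ points of $T'$. The $Lq_a$ wings on side $a$ partition the graph, and each contains at most $L$ points of $T$. By (a), at least $\mu L/2$ of them are heavy. Lemma 1 therefore gives two heavy wings $\Lambda_1,\Lambda_2$ that are joined.

Put $d_a=|T'\cap\Lambda_a|/L\ge\mu/(2q_a)$. Apply (c) to the sets $T'\cap\Lambda_a$, once for $S^{\mathrm R}$ and once for $S^{\mathrm B}$, and add the two inequalities:
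$$(1-\rho_{\mathrm R}-\rho_{\mathrm B})d_1d_2\le2\alpha_2d_1+2\alpha_1d_2+12L^{-1/8}.$$
Dividing by $d_1d_2$ gives
$$\frac1{4k}\le\frac{16\delta}{\gamma\mu}+\frac{48q}{\mu^2L^{1/8}}\le129\,\theta,$$
which is false for large $k$. ∎

### 4.4 One step

An *$(x,y)$-gadget* is a gadget with exactly the types $(\mathrm R,x)$ and $(\mathrm B,y)$. When we write a number as $Cx'$ or as $x'+x''$, we call $x'$ (and $x''$) its *parents*.

**Lemma 10.** *There is $Q=O(h^3)$ with the following property. Let $x\le k$ have parents at most $\lceil k/2\rceil$, and let $y\le s$ have parents at most $\lceil s/2\rceil$. Let $\delta\le\gamma^D$ and $\kappa\ge Q\log(1/\delta)$.*

*Suppose we have an $(x',y)$-gadget for each parent $x'$ of $x$, and an $(x,y')$-gadget for each parent $y'$ of $y$. Suppose all have accuracy $\delta^Q$, weight at least $e^{-w}$ and cost at most $\kappa$. Then there is an $(x,y)$-gadget with accuracy $\delta$, weight at least $e^{-Qw}$ and cost at most $Q\kappa$.*

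*Proof.* In each given gadget, make the parent's marking active. If both operations are multiplications, use Lemmas 7 and 8. If both are additions, use Lemmas 7 and 9 with four unshared inputs. In both cases $\log N=O(\kappa)$, so (2) gives the result.

Now suppose $x=x_1+x_2$ and $y=2^hy_0$. The remaining case is identical with the colours exchanged. Let $G^{(0)}$ be the $(x,y_0)$-gadget. For $j=1,\dots,h$, build $G^{(j)}$ by Lemmas 7 and 9 from three inputs:

- $G^{(j-1)}$, which is shared and has active type $(\mathrm B,2^{j-1}y_0)$;
- the $(x_1,y)$-gadget and the $(x_2,y)$-gadget, one on each side.

The output types are $(\mathrm R,x)$ with accuracy $\delta$, and $(\mathrm B,2^jy_0)$ with accuracy $\delta^{2(h-j)+1}$. The only other type is $(\mathrm B,y)$. Lemma 9 applies because $\delta\le\gamma^3$ and we may take $Q\ge2h+1$. So $G^{(h)}$ is an $(x,y)$-gadget with accuracy $\delta$.

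In every round $q\le e^{2\kappa}$, so $\log N=O(\kappa)$. By (2), each round adds $O(\kappa)$ to $\log n(G^{(j)})$. Each round therefore adds $O(h\kappa)$ to $\log m(G^{(j)})$, and hence $O(h^2\kappa)$ to $\log|G^{(j)}|$. It also adds $O(w)$ to $\log(1/\eta)$. There are $h$ rounds. ∎

To recover a seed we must keep track of cells. Call a gadget with cells *$t$-tidy* if:

- every clique has span at most $s$;
- every block of a blue marking is transversal;
- every clique in a block of type $(\mathrm R,x)$ has span at most $x/t$.

**Lemma 11.** *If $k/t\le\lfloor s/2\rfloor$ and the gadgets given in Lemma 10 are $t$-tidy, then so is the gadget it produces.*

*Proof.* In each use of Lemma 7, take as cells the products of input cells, separately in each copy of $H$. Inherited blocks, and cliques within a copy of $H$, lie in rows and so keep their properties. Blue sections are transversal, because in each fibre they are products of transversal sets.

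A clique in a connector from Lemma 8 consists of at most $C$ cliques in active blocks. Its span is at most $\max(k/t,s)=s$. In a red section its span is at most $Ct_{\mathrm R}/t$.

A clique meeting two fibres of a connector from Lemma 9 has span at most
$$\sum_a\max(x_a/t,y_a)\le\lceil s/2\rceil+\lfloor s/2\rfloor=s,$$
by (3). In a red section every clique has span at most $(x_1+x_2)/t$. ∎

## 5. Many steps

For $1\le t\le k$ put
$$d(t)=\lceil8\log_C(k/t)\rceil+10C^2,\qquad E(t)=Q^{d(t)}.$$

**Proposition 12.** *Let $t_{\mathrm R},t_{\mathrm B}$ be positive integers with $2t_{\mathrm R}\le k$ and $2t_{\mathrm B}\le s\le k$. Put $E=E(\min(t_{\mathrm R},t_{\mathrm B}))$ and $\tau=2\sqrt{ks}$. Let $\lambda,\kappa>0$ satisfy*
$$\kappa\ge E\lambda,\qquad \lambda^2\ge16D^2\tau E\kappa.\tag{4}$$
*Suppose that for each colour $c$ and each integer $x\in[t_c,2t_c)$ there is a gadget with the single type $(c,x)$, accuracy $e^{-E\lambda}$, weight at least $e^{-w}$ and cost at most $\kappa$.*

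*(a) There is a gadget with the single type $(\mathrm B,s)$, accuracy $e^{-\lambda}$, weight at least $e^{-2Ew}$ and cost at most $E\kappa$.*

*(b) Suppose also that the blue gadgets have cells as in Lemma 6, that $k/t_{\mathrm R}\le\lfloor s/2\rfloor$, and that $Ew\le\sqrt k/2$. Then there is an $s$-seed with at most $e^{E\kappa}$ vertices.*

*Proof.* A *chain over $t$* is a sequence of integers in which each term either lies in $[t,2t)$ or has parents earlier in the sequence. Every integer in $[t,(C+1)t)$ is a sum of at most $C$ integers from $[t,2t)$, so it ends a chain of length at most $2C$. Every larger integer has the form $Cx'+r$ with $x'\ge t$ and $t\le r<t+C$. Hence every $x\ge t$ ends a chain of length at most $2\log_C(x/t)+2C(C+1)$ whose terms are at most $x$.

Apply this to $\lfloor k/2\rfloor$ and $\lceil k/2\rceil$, and add the two. We get a chain $x_1,\dots,x_a=k$ over $t_{\mathrm R}$ in which all parents are at most $\lceil k/2\rceil$. In the same way we get a chain $y_1,\dots,y_b=s$ over $t_{\mathrm B}$ in which all parents are at most $\lceil s/2\rceil$. Their lengths satisfy $a+b\le d$, where $E=Q^d$.

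Put $n_*=e^{E\kappa}$. By (4) we have $\lambda\ge16D^2\tau$, and
$$\log(1/\gamma)\le2\tau+\sqrt{2\tau E\kappa}\le\lambda/D.$$
Thus $e^{-\lambda}\le\gamma^D$.

By induction on $i+j$, we construct an $(x_i,y_j)$-gadget with

- accuracy $\exp(-\lambda Q^{d-i-j})$,
- weight at least $\exp(-Q^{i+j}w)$,
- cost at most $Q^{i+j}\kappa$.

If $x_i<2t_{\mathrm R}$ or $y_j<2t_{\mathrm B}$, take the corresponding given gadget and add a singleton marking. Otherwise apply Lemma 10. The cost bounds, which also hold for the intermediate graphs in Lemma 10, show that no graph has more than $n_*$ vertices.

We end with a $(k,s)$-gadget of accuracy $e^{-\lambda}\le\theta$ and weight $\eta\ge e^{-Ew}$. In an admissible colouring every set is $(\mathrm R,k)$-free, so every red core has density less than $\theta$ in its block. Hence at most a $\theta/\eta$ fraction of the vertices are rich in the red marking. Discarding that marking and halving the weight proves (a).

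For (b), give each initial red gadget a single cell. All the initial gadgets are then $t_{\mathrm R}$-tidy. By Lemma 11, so is the final gadget. Since $\eta\ge\sqrt\theta$, in an admissible colouring at least half the vertices are rich in the blue marking. So some blue core has density at least $\eta/2\ge\theta$ in its block, and therefore contains a blue $K_s$. By tidiness this clique is transversal, and all cliques have span at most $s$. ∎

## 6. Proof of the Theorem

Since $Q=O(h^3)$ and $C=2^h$, we can fix $h$ so that $8\log_CQ\le1/800$. Then
$$E(t)^8\le A_0(k/t)^{1/100}\tag{5}$$
for an absolute constant $A_0$. Let $\psi(s)$ be the logarithm of the least order of an $s$-seed. We prove two estimates, with an absolute constant $A_1$.

**First estimate.** *If $k^{0.6}\le s\le k$, then*
$$\psi(s)\le A_1k^{1/100}\sqrt{ks}.\tag{6}$$

Put $E=E(1)$, $t=\lceil\sqrt k\rceil$ and $\lambda=32D^2E^4\sqrt{ks}$. For each $x\in[t,2t)$, apply Proposition 12(a) with $x$ in place of $s$. Use $t_{\mathrm R}=t_{\mathrm B}=1$, single vertices as the initial gadgets, and $(E\lambda,E^2\lambda,2)$ in place of $(\lambda,\kappa,w)$. After exchanging colours, we have a gadget of type $(\mathrm R,x)$ with accuracy $e^{-E\lambda}$, weight at least $e^{-4E}$ and cost at most $E^3\lambda$.

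Now apply Proposition 12(b) with $t_{\mathrm R}=t$, $t_{\mathrm B}=1$, $\kappa=E^3\lambda$ and $w=4E$. The initial blue gadget is a single vertex. The hypotheses hold by (5) and the choice of $\lambda$. We obtain $\psi(s)\le E^4\lambda=32D^2E^8\sqrt{ks}$, which gives (6).

**Second estimate.** *If $t$ is an integer with $k^{0.6}\le t\le s/2$, and $s\le k$, then*
$$\psi(s)\le A_1(k/t)^{1/100}\big(\psi^*+\sqrt{ks}\big),\qquad\text{where }\ \psi^*=\max_{t\le x<2t}\psi(x).\tag{7}$$

Put $E=E(t)$, $\lambda=\psi^*+64M_2D^2E^2\sqrt{ks}$ and $\kappa=2M_2E\lambda$. For each $x\in[t,2t)$, Lemma 6 gives a gadget of type $(\mathrm B,x)$ with accuracy $e^{-E\lambda}$ and cost at most $M_2(\psi^*+E\lambda)\le\kappa$. Exchanging colours gives the red gadgets. Proposition 12(b), with $t_{\mathrm R}=t_{\mathrm B}=t$ and $w=2$, gives $\psi(s)\le2M_2E^2\lambda$. Now (7) follows from (5).

**The induction.** Fix $0<\beta<1/2$ with $2A_1\beta^{0.24}\le1/2$, and let $A$ be large in terms of $A_1$ and $\beta$. We show by induction on $s$ that
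$$\psi(s)\le Ak(s/k)^{1/4}\qquad\text{for }k^{0.6}\le s\le k.\tag{8}$$
Write $z=s/k$ and $t=\lfloor\beta z^2k\rfloor$.

If $t<k^{0.6}$, then $z^{1/4}\le(2/\beta)^{1/8}k^{-1/20}$. So (6) gives
$$\psi(s)\le A_1k^{1/100}\,kz^{1/2}\le Akz^{1/4}.$$

Otherwise $k^{0.6}\le t\le s/2$ and $k/t\le2/(\beta z^2)$. By induction, $\psi^*\le Ak(2\beta z^2)^{1/4}$. So (7) gives
$$\psi(s)\le\big(2A_1\beta^{0.24}A+2A_1\beta^{-0.01}\big)kz^{0.48}\le Akz^{1/4}.$$
This proves (8).

Taking $s=k$, we obtain a $k$-seed with at most $e^{Ak}$ vertices. It is $K_{k+1}$-free, and every red/blue colouring of its edges contains a monochromatic $K_k$. Hence $f(k)\le e^{Ak}$. ∎
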